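\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{Claim}[prop]{Claim}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\sW{\mathfrak W}
\def\sw{\mathfrak w}
\def\dist{\operatorname{dist}}
\def\capa{\operatorname{Cap}}

\title{Transience of aperiodic and Poisson Lorentz gases\\ in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

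\begin{abstract}
We prove the transient half of P\'olya's theorem for Lorentz gases at fixed density, without periodicity. In $\R^d$, $d\ge3$, almost every trajectory tends to infinity for every configuration of separated, uniformly convex scatterers with uniformly finite horizon. The same holds almost surely in the unbounded free component of a Poisson configuration of overlapping balls, at every density for which the balls do not percolate. No assumption is made on the complexity of the singularities, and no rate of mixing is used. The proof covers the phase space by product sets defined by conditions on itineraries. It shows that these sets form a connected network, and bounds the Dirichlet energy of a hitting probability on this network by the flux of escaping trajectories.
\end{abstract}
\tableofcontents

\section*{Introduction}
By P\'olya's theorem, the simple random walk on $\Z^d$ is recurrent for $d\le2$ and transient for $d\ge3$. The Lorentz gas is the basic deterministic counterpart of this walk. One fixes a locally finite family $\omega=(O_a)_a$ of convex bodies in $\R^d$, the \emph{scatterers}. A point moves at unit speed in the \emph{free region} $\cD=\R^d\setminus\bigcup_aO_a$ and is reflected specularly at its boundary. The motion preserves the Liouville measure on $\cD\times S^{d-1}$, to which the words ``almost every trajectory'' refer. The question is whether the trajectories return or go to infinity. It has been studied in three settings.

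\paragraph{Periodic gases} In the plane, with finite horizon, the central limit theorem of Bunimovich and Sinai \cite{BS} implies recurrence, as shown by Conze \cite{Co} and Schmidt \cite{Sc}. In higher dimension the singularities of the dynamics are much harder to control. The local ergodic theorem of Sinai and Chernov \cite{SC} was established for algebraic scatterers in \cite{BCST}, and under a growth condition in \cite{BBT}. B\'alint and T\'oth \cite{BT} proved exponential mixing assuming that the singularities have subexponential complexity. For dimension three, see also the recent preprint \cite{S3}.

\paragraph{Aperiodic gases} Here there is no quotient of finite measure. Lenci \cite{Le03,Le06} proved that a recurrent planar gas of bounded geometry is ergodic, and that recurrence is topologically typical. The K-property of such gases is studied in \cite{CL}.

\paragraph{The Poisson gas} In the classical random model the scatterers are balls centered at the points of a Poisson process. It is well understood in the Boltzmann--Grad limit, where the volume fraction of the balls tends to zero \cite{Sp,BBS}. Lutsko and T\'oth \cite{LT} obtained a Brownian limit in dimension three, over times which diverge as the volume fraction vanishes. These theorems do not describe the behavior as $t\to\infty$ at a fixed density.

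\bigskip
We prove transience for $d\ge 3$ in the last two settings. Fix $\kappa\ge2$. From now on a scatterer is a compact convex body with $C^2$ boundary, whose principal curvatures lie in $[1/\kappa,\kappa]$ and whose shape operator is $\kappa$-Lipschitz. Let $\mu=\cos\varphi\,dz\,dv$ be the usual invariant measure on collisions. For a finite set $A$ of scatterers, put
\[\capa(A):=\mu\{\text{collisions with }A\text{ after which the trajectory never hits }A\text{ again}\}.\]

\begin{thm}\label{A}
Let $d\ge3$ and $\eta,L>0$. Suppose that any two scatterers are at distance at least $\eta$, and that every segment of length $L$ contains the center of a ball of radius $\eta$ lying in a scatterer. Then almost every trajectory tends to infinity.

Moreover there are $c,R_0>0$, depending only on $d,\kappa,\eta,L$, such that $\capa(A)\ge cR^{d-2}$ whenever $A$ is the set of scatterers meeting a ball of radius $R\ge R_0$.
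\end{thm}

The configuration in Theorem \ref{A} is deterministic and need not have any statistical homogeneity. In the next theorem the scatterers overlap, the free region has corners and arbitrarily narrow passages, and the free flights are unbounded. Let $\lambda_c=\lambda_c(d)>0$ be the critical intensity for percolation of a union of Poisson unit balls.

\begin{thm}[Main result]\label{B}
Let $d\ge3$ and $0<\lambda<\lambda_c$. Let the scatterers be the unit balls centered at the points of a Poisson process of intensity $\lambda$ in $\R^d$. Then, for almost every configuration, almost every trajectory in the unbounded component of $\cD$ tends to infinity.
\end{thm}

The assumption $\lambda<\lambda_c$ serves only to check a finite-size connectivity property of the set $\cD$. The conclusion holds at every intensity with this property (Proposition \ref{criterion}). To our knowledge, neither theorem was known, for any fixed $\lambda>0$ in the case of the second.

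\section*{Structure of the paper}
\paragraph{In Section \ref{s1},} we define \emph{tame} configurations, a class which contains those of both theorems. We compare a billiard orbit with any broken line which minimizes length among those visiting the same scatterers. This variational view of orbits is classical, see for instance \cite{BFK}. The comparison uses a finite-difference version of the monotone quadratic form of \cite{SC,LW}.

\paragraph{In Section \ref{s2},} we construct \emph{rectangles}: sets of orbits in which the past of any orbit can be joined to the future of any other. They are of the same nature as the bases of Young's towers \cite{Yo}. We define them by a condition on words which limits the approach to the singularities in terms of the elapsed time. A combinatorial condition of this kind, with the critical region in place of the singularities, defines the regular sequences of \cite{Be} for H\'enon maps.

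\paragraph{In Section \ref{s3},} we prove that the rectangles over a component of $\cD$ form a connected graph. This is a local ergodic theorem. It uses a tail bound as in \cite{SC,LW}. In place of estimates on neighborhoods of the iterated singular sets, it uses De Giorgi's theorem on sets of finite perimeter. Compactness then makes the connections uniform.

\paragraph{In Section \ref{s4},} we average a hitting indicator over the rectangles and bound the Dirichlet energy of these averages by the escaping flux. The model is the inequality between the capacity of a non-reversible Markov chain and that of its symmetrization \cite{GL}.

\paragraph{In Section \ref{s5},} we deduce both theorems from the transience of a graph. For the Poisson gas this graph comes from a dependent percolation. We treat it by the renormalization of \cite{Go} and the method of flows \cite{Ly}; the independent case is the theorem of \cite{GKZ}.

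\paragraph{In Appendices \ref{aA} and \ref{aB},} we prove the estimates of Section \ref{s1} and the absolute continuity statement of Section \ref{s2}.

\paragraph{Open questions} We do not reach all the intensities at which $\cD$ has an unbounded component. What is missing is a statement of percolation theory.
\begin{ques} Does the hypothesis of Proposition \ref{criterion} hold at every intensity below the percolation threshold of $\cD$?\end{ques}
\begin{ques} Does the first assertion of Theorem \ref{A} hold without any assumption on the horizon?\end{ques}

\section{Tame configurations and weak orbits}\label{s1}
\subsection{Flights and their clearance}
Fix $d\ge3$ and $0<\eta\le1/2$.

\begin{defi}
A configuration is \emph{$L$-tame at} $o\in\R^d$, where $L\ge1$, if for every $R\ge1$ the open ball $B=B(o,R)$ satisfies:
\begin{itemize}
\item[$(T_1)$] at most $LR^{d+1}$ scatterers meet $B$;
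\item[$(T_2)$] every segment of length $L\sqrt R$ in $B$ contains the center of a ball of radius $\eta$ lying in a scatterer;
\item[$(T_3)$] two scatterers which meet $B$ and are at distance less than $\eta$ are unit balls, with centers at distance at least $R^{-8}/L$.
\end{itemize}
\end{defi}

Until Section \ref{uniformsec} the configuration is $L$-tame at $0$, and $B_R=B(0,R)$. The letters $c,C$ denote positive constants depending on $d,\kappa,\eta,L$, and on other data when we say so. For $R\ge L^2$ put $H(R)=2L\sqrt R$. Applying $(T_2)$ in $B_{4R}$ gives:
\begin{equation}\label{horizon}
\text{every segment of length $H(R)$ starting in $B_R$ reaches depth $\eta$ in a scatterer.}
\end{equation}
A scatterer $O$ lies in the ball of radius $\kappa$ tangent to it at any boundary point. Hence it has diameter at most $2\kappa$, and its outer normal $n$ satisfies
\begin{equation}\label{convex}
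\langle z-z',n(z)\rangle\ge|z-z'|^2/(2\kappa)\qquad(z\in\partial O,\ z'\in O).
\end{equation}

A \emph{flight} is an oriented segment $x=[z_0,z_1]$ which meets the scatterers exactly at its endpoints, transversally, each endpoint lying on a single scatterer. The set $M$ of flights is a manifold, locally identified with the space of oriented lines, and $\mu$ is the invariant measure on lines. The map $T$ sending a flight to the next one is $C^1$ where it is defined. It is a $\mu$-preserving bijection modulo null sets.

An orbit, or a piece of orbit, is \emph{regular} if it consists of flights. Its collision points are $z_k\in\partial O_{a_k}$ and its \emph{itinerary} is $(a_k)$. The flight $k$ is $[z_k,z_{k+1}]$, with length $\tau_k$ and direction $v_k$. Thus
\[v_k-v_{k-1}=\theta_kn(z_k),\qquad\theta_k=2\cos\varphi_k\in(0,2].\]
The \emph{past} of $x\in M$ is $(a_k)_{k\le0}$ and its \emph{future} is $(a_k)_{k\ge1}$.

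\begin{lemm}\label{finite}
A regular orbit has finitely many collisions in any bounded time interval.
\end{lemm}
\begin{proof}
Suppose the collisions of $q(t)$ accumulate at a point $p$ as $t\uparrow t_0$. Near $t_0$ only scatterers containing $p$ are hit. The function $h(t)=|q(t)-p|^2-(t-t_0)^2$ is affine between collisions. By \eqref{convex}, $h'$ has a positive jump at each collision outside $p$. Also $h\le0$, and $h,h'\to0$ as $t\uparrow t_0$. A convex function with these properties vanishes. So all these collisions occur at $p$, which is absurd.
\end{proof}

\begin{defi}
The \emph{clearance} $\rho(x)$ of a flight $x=[z_0,z_1]$ is the least of the numbers
\[\theta_i^2,\qquad\theta_i\dist(z_i,O_a)\ \ (a\ne a_i),\qquad\dist([z_0,z_1],O_a)\ \ (a\ne a_0,a_1),\qquad i=0,1.\]
\end{defi}
In particular the length of $x$ is at least $\rho(x)/\theta_i\ge\rho(x)/2$.

\begin{lemm}\label{clear}
With $K_0=2d+10$, we have $\mu\{x:\ z_0\in B_R,\ \rho(x)<\epsilon\}\le CR^{K_0}\epsilon$ for $R\ge1$.
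\end{lemm}
\begin{proof}
We may assume $\epsilon$ small. Only the pairs of scatterers $O,O'$ meeting $B_{CR}$ matter, and there are at most $CR^{2d+2}$ of them. The flights with an endpoint $z$ on $O$ at which $\theta^2<2\epsilon$ have measure at most $C\epsilon$.

The area of $\{z\in\partial O\setminus O':\dist(z,O')<s\}$ is at most $CR^8s$. This is clear if $\dist(O,O')\ge\eta$. Otherwise $O,O'$ are unit balls with centers at a distance $u\ge cR^{-8}$. The squared distance from $z$ to the center of $O'$ is then $1+u^2-2u\cos\alpha$, where $\cos\alpha$ has a bounded density on $\partial O$ because $d\ge3$. As $\mu$ has density $\theta/2$, the flights with $\theta\dist(z,O')<2\epsilon$ have measure at most $CR^8\epsilon$.

A remaining flight has both endpoints at distance at least $\epsilon$ from all third scatterers. If it passes closer than $\epsilon$ to one of them, then its whole line is at a distance in $(0,\epsilon)$ from that scatterer. Such lines have measure at most $C\epsilon$.
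\end{proof}

\subsection{Weak orbits}
\begin{defi}
A \emph{weak orbit} with itinerary $(a_k)$ consists of points $z'_k\in O_{a_k}$ and vectors $|v'_k|\le1$ with the following properties. First, $z'_{k+1}-z'_k=\tau'_kv'_k$, where $\tau'_k=|z'_{k+1}-z'_k|$. Second, at each non-extreme vertex, $v'_k-v'_{k-1}$ belongs to the outer normal cone of $O_{a_k}$ at $z'_k$.
\end{defi}
These are the optimality conditions for the convex function $\sum|z'_{k+1}-z'_k|$. Hence a weak orbit minimizes length between any two of its vertices, and weak orbits exist for every finite itinerary with prescribed endpoints. By a diagonal argument they exist for every infinite itinerary. A weak orbit is allowed to run through scatterers. Regular orbits are weak orbits.

Consider a regular orbit and a weak orbit with the same itinerary. Put
\[\Delta_k=z_k-z'_k,\quad w_k=v_k-v'_k,\quad Q_k^-=\langle\Delta_k,w_{k-1}\rangle,\quad Q^+_k=\langle\Delta_k,w_k\rangle,\]
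\[e_k=\langle\Delta_k,v_k-v_{k-1}\rangle,\qquad f_k=\langle v_k,w_k\rangle.\]
The normal cone condition, \eqref{convex}, and the fact that $|v'_k|=1$ when $\tau'_k>0$ give
\begin{equation}\label{mono}
Q_k^+-Q_k^-\ge e_k\ge\frac{\theta_k|\Delta_k|^2}{2\kappa},\qquad Q^-_{k+1}-Q^+_k=(\tau_k+\tau'_k)f_k,\qquad f_k\ge\frac{|w_k|^2}2.
\end{equation}
So $Q$ is nondecreasing along the orbit, and $|Q|\le4\kappa$.

A \emph{window} is a piece of regular orbit contained in some $B_R$, with length between $H$ and $3H$, where $H=H(R)$. Flights in $B_R$ are shorter than $H$, so every longer piece in $B_R$ splits into windows.

\begin{lemm}\label{window}
Let $E$ be the increase of $Q$ over a window. Then $|Q|\le CE$ throughout the window. For each flight $k$ of the window, $z'_k$ and $z'_{k+1}$ lie within $C\sqrt{HE}$ of the line of that flight.
\end{lemm}

The weak orbit is \emph{$\epsilon$-close along the flight $k$} if $z'_k,z'_{k+1}$ lie within $\epsilon$ of its line and $e_k,e_{k+1}\le\epsilon^2$.

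\begin{lemm}\label{stable}
Suppose that the weak orbit is $\epsilon$-close along the flight $k$, whose clearance is $\rho_k\ge100\epsilon$. Then $|\Delta_j|\le6\epsilon/\theta_j$ for $j=k,k+1$, and $|w_k|\le3\epsilon/\tau_k$. If the flights $k\pm1$ satisfy the same hypothesis, each with its own $\epsilon$, then $[z'_k,z'_{k+1}]$ is a flight of clearance at least $\rho_k/4$, with specular reflection at both ends.
\end{lemm}
Both lemmas are proved in Appendix \ref{aA}.

\begin{coro}\label{decay}
\textup{(a)} Over a window where $Q\ge0$, $Q$ is multiplied by at least $1+c$. Over a window where $Q\le0$, $|Q|$ is divided by at least $1+c$. In particular $Q\ge0$ if the common itinerary is infinite in the past, and $Q\le0$ if it is infinite in the future.

\textup{(b)} Let $n$ be large and let the regular piece lie in $B_{20n}$. Then the weak orbit is $e^{-c\sqrt n}$-close along every flight separated from both ends by a time at least $n/20$.
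\end{coro}
\begin{proof}
Part (a) follows from $|Q|\le CE$ and the boundedness of $Q$. In (b), there are at least $c\sqrt n$ windows on each side of a window surrounding the flight. On the latter $|Q|\le e^{-c\sqrt n}$ by (a), and Lemma \ref{window} applies.
\end{proof}

\begin{rema}\label{linear}
Apply \eqref{mono} and Lemma \ref{window} to a $C^1$ family of regular pieces, and differentiate. We obtain the same inequalities for its derivative $\xi=(\delta z_k,\delta v_k)$, with $Q_k^+(\xi)=\langle\delta z_k,\delta v_k\rangle$. The increments of $Q(\xi)$ are nonnegative quadratic forms in $\xi$.
\end{rema}

\section{Rectangles}\label{s2}
\subsection{Clear itineraries}
For a finite word $\sw$, let $|\sw|$ be the least length of a broken line visiting its scatterers in order. A regular piece with itinerary $\sw$ has length between $|\sw|$ and $|\sw|+4\kappa$. For a bi-infinite sequence $(a_k)$ put
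\[k^+(n)=\min\{k\ge1:|a_1\cdots a_k|\ge n\},\qquad k^-(n)=\max\{k\le0:|a_k\cdots a_0|\ge n\}.\]
The first depends only on the future and the second only on the past. Put $K=K_0+12$. A regular piece is \emph{$n$-clear on} an interval of indices if every flight with an endpoint indexed in that interval has clearance greater than $n^{-K}$.

\begin{defi}
For a real $N\ge1$, let $Y_N$ be the set of sequences such that $O_{a_0}$ meets $B_N$, all the $k^\pm(n)$ are finite, and the following hold for $n=N,2N,4N,\dots$
\begin{itemize}
\item[$(Y^0)$] The word $a_{k^-(2N)}\cdots a_{k^+(2N)}$ is the itinerary of a regular piece which is $N$-clear on $[k^-(N),k^+(N)]$.
\item[$(Y^+_n)$] The word $a_1\cdots a_{k^+(4n)}$ is the itinerary of a regular piece which is $n$-clear on $[k^+(n),k^+(2n)]$.
\item[$(Y^-_n)$] The word $a_{k^-(4n)}\cdots a_0$ is the itinerary of a regular piece which is $n$-clear on $[k^-(2n),k^-(n)]$.
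\end{itemize}
\end{defi}
We call these pieces \emph{witnesses}. They need not belong to a common orbit.

\begin{prop}\label{shadow}
There is $N_0=N_0(d,\kappa,\eta,L)$ such that, for $N\ge N_0$, each sequence of $Y_N$ is the itinerary of a unique regular orbit. The flight of this orbit at time $t$ has clearance at least $c(N+|t|)^{-K}$. The set $Y_N$ is thereby identified homeomorphically with a compact subset of $M$.
\end{prop}
\begin{proof}
Take a weak orbit with the given itinerary and compare it with a witness of scale $n$. By Corollary \ref{decay}(b) it is $e^{-c\sqrt n}$-close along the flights which are required to be clear. For $N$ large, Lemma \ref{stable} shows that it is regular between the corresponding indices, with clearance at least $n^{-K}/4$. These intervals cover all the flights. Two regular orbits with the same itinerary have $Q\equiv0$, so they coincide by \eqref{mono}.

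The clearance bounds the number of collisions up to time $t$ by a polynomial in $N+|t|$. Hence $Y_N$ is compact for the product topology. The map to $M$ is continuous by Corollary \ref{decay}(b) and Lemma \ref{stable}.
\end{proof}

The same two statements give the following, together with its time reverse.
\begin{coro}\label{close}
Let $x,x'\in Y_N$ have the same symbols at all indices $k\le k^+(m)$, or the same past if $m=0$. Then their collision points and velocities at any time $t\le2m/3$ differ by at most $C_Ne^{-c\sqrt{m+|t|}}$.
\end{coro}

A given flight is preceded or followed within time $5n$ by at most $Cn/s$ flights of length at least $s$. So Lemma \ref{clear} and the invariance of $\mu$ give, for $s\le 1\le n$,
\begin{equation}\label{tail0}
\mu\{x:\ z_0\in B_{2n},\ \tau_0\ge s,\ \text{some flight within time $5n$ has }\rho\le\epsilon\}\le Cs^{-1}n^{K_0+1}\epsilon.
\end{equation}
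Call a regular orbit \emph{tempered} if its clearance at time $t$ is bounded below by a positive multiple of $(1+|t|)^{1-K}$. By \eqref{tail0} and the Borel--Cantelli lemma, almost every orbit is tempered. A tempered orbit is its own witness, so it belongs to $Y_N$ for all large $N$.

\subsection{Product structure}
\begin{defi}
Let $N\ge N_0$. Let $\sW^-$ and $\sW^+$ be finite sets of words, of the forms $a_{k^-(2N)}\cdots a_0$ and $a_1\cdots a_{k^+(2N)}$ respectively, with $O_{a_0}$ meeting $B_N$. Assume that every concatenation in $\sW^-\sW^+$ satisfies $(Y^0)$. Let $\hat\Lambda$ be the set of $x\in M$ whose central word belongs to $\sW^-\sW^+$. The set $\Lambda=\hat\Lambda\cap Y_N$ is a \emph{rectangle}. Its \emph{size} is the maximum of $N$ and of the numbers of letters of these words.
\end{defi}

For $x,y\in\Lambda$, the sequence with the past of $x$ and the future of $y$ is again in $\Lambda$. We denote it by $[x,y]$. Comparison with the witness of $(Y^0)$ shows that
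\begin{equation}\label{long}
\tau_0\ge N^{-K}/8\quad\text{on }\hat\Lambda.
\end{equation}
If $x\in\hat\Lambda$ violates $(Y_n^\pm)$, then its own orbit is not a witness. Hence \eqref{tail0} gives
\begin{equation}\label{tail}
\mu\{x\in\hat\Lambda:\ x\text{ violates some }(Y^\pm_m)\text{ with }m\ge n\}\le C_Nn^{-10}.
\end{equation}

\begin{prop}\label{product}
The involution $\Phi(x,y)=([x,y],[y,x])$ of $\Lambda\times\Lambda$ has a continuous Jacobian $\Theta$ with respect to $\mu\otimes\mu$, and $|\log\Theta|\le C_N$. If $x,x'\in\Lambda$ have the same symbols at all indices $k\le k^+(m)$, then
\[|\Theta(x,y)-\Theta(x',y)|\le C_Ne^{-c\sqrt m}.\]
\end{prop}
This is proved in Appendix \ref{aB}.

\section{Connectivity of the rectangles}\label{s3}
Fix a countable unbounded set of parameters $N\ge N_0$, chosen so that no number $2^jN$ is of the form $|\sw|$. The rectangles with these parameters form a countable family, which covers $M$ modulo a null set. Two of them are \emph{adjacent} if their intersection has positive measure. For a component $W$ of $\cD$, let $M_W$ be the set of flights through $W$.

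\begin{prop}\label{connected}
Any two rectangles which meet $M_W$ in positive measure are joined by a finite chain of adjacent rectangles.
\end{prop}

Let $X$ be the union of the rectangles of one class for this chain relation. Let $Z$ be the null set formed by the non-tempered points and by the null intersections of two rectangles. If $x,y\notin Z$ lie in a common rectangle, then $1_X(x)=1_X(y)$. We regard $1_X$ as a function on $\cD\times S^{d-1}$ which is constant along flights. Since $W\times S^{d-1}$ is connected, it suffices to show that $1_X$ is almost everywhere constant near each point $(q_0,v_0)$.

\subsection{Brackets in a cross-section}
Let $\Sigma\subset\cD$ be a small closed flat disc centered at $q_0$ and orthogonal to $v_0$. A line crossing $\Sigma$ in a direction $v$ near $v_0$ has coordinates $(q,p)$, where $q\in\Sigma$ and $p$ is the projection of $v$ to $v_0^\perp$. Let $U$ be a small ball around $(q_0,0)$ in these coordinates. Modulo a null set $U\subset M$, and $\mu=dq\,dp$. In this subsection and the next, constants may depend on $\Sigma$. Put $Q(\delta q,\delta p)=\langle\delta q,\delta p\rangle$.

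We cut the orbit of $x\in U$ at $\Sigma$. The clearance of each of the two half-flights is defined as before, with $\theta=1$ at the end lying on $\Sigma$. Lemmas \ref{window} and \ref{stable} hold for pieces ending on $\Sigma$, with the same proofs, if $\epsilon$-closeness at this end means $|\Delta|\le\epsilon$.

Let $S^-\subset U$ be the set of points whose backward orbit is not regular. For $x\notin S^-$ put
\[r^-(x)=\inf\rho\, e^{c_1\sqrt t}.\]
The infimum is over the backward half-flight and all earlier flights, $t$ is the time separating the flight from $\Sigma$, and $c_1>0$ is a small constant. Define $S^+$ and $r^+$ in the same way for the forward orbit.

\begin{Claim}\label{bracket}
Let $x,y\in U$ have regular orbits and be close to each other. There is a weak orbit with the past of $x$ and the future of $y$, which crosses $\Sigma$ along a line $z$ such that
\[|z-x|+|z-y|\le C|x-y|,\qquad Q(z-x)\ge c|z-x|^2,\qquad Q(z-y)\le-c|z-y|^2.\]
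If $r^-(x)\ge C|z-x|$, its backward part is regular, with clearances at least a quarter of those of $x$. The same holds for its forward part and $y$ if $r^+(y)\ge C|z-y|$.
\end{Claim}
\begin{proof}
Insert the convex set $\Sigma$ in the itinerary between the past of $x$ and the future of $y$, and take a weak orbit. Let $q$ be its vertex on $\Sigma$. Let $v^-,v^+$ be the incoming and outgoing unit vectors there, with projections $p^\pm$. Corollary \ref{decay}(a), Lemma \ref{window} and \eqref{mono}, applied to the windows adjacent to $\Sigma$, give
\[\langle q_x-q,p_x-p^-\rangle\ge c(|q_x-q|^2+|v_x-v^-|^2),\qquad\langle q_y-q,p_y-p^+\rangle\le-c(|q_y-q|^2+|v_y-v^+|^2).\]
The normal cone condition gives $\langle q_x-q,p^+-p^-\rangle\le0$. Therefore
\begin{align*}
c|q_x-q|^2&\le\langle q_x-q,p_x-p^+\rangle\\
&=\langle q_x-q,p_x-p_y\rangle+\langle q_y-q,p_y-p^+\rangle+\langle q_x-q_y,p_y-p^+\rangle\\
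&\le|q_x-q|\,|x-y|+C|x-y|^2.
\end{align*}
So $|q_x-q|$ and $|q_y-q|$ are at most $C|x-y|$, and then so are $|v_x-v^-|$ and $|v_y-v^+|$. In particular $q$ is interior to $\Sigma$, whence $p^+=p^-$ and $v^+=v^-$. This defines $z$.

By Corollary \ref{decay}(a), $0\le Q\le C|z-x|^2e^{-c\sqrt t}$ at time $-t$. By Lemma \ref{window} the weak orbit is $C|z-x|e^{-c_1\sqrt t}$-close to the orbit of $x$ at that time, if $c_1$ is small. Lemma \ref{stable} finishes the proof.
\end{proof}

Suppose that $x,y\notin Z$, and that the conditions on $r^\pm$ hold for both pairs $(x,y)$ and $(y,x)$. Then the four orbits are tempered. They lie in $Y_N$ for a large $N$, hence in one rectangle with at most two words on each side. Thus
\begin{equation}\label{same}
1_X(x)=1_X(y).
\end{equation}

\begin{Claim}\label{sigma}
For $s>0$, the measures $\delta^{-1}\mu|_{\{r^\pm<s\delta\}}$ on $U$ have mass at most $Cs$. Each of their weak limits as $\delta\to0$ is carried by $S^\pm$.
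\end{Claim}
\begin{proof}
An orbit crosses $\Sigma$ a bounded number of times per unit time. By Lemma \ref{clear}, the set of $x\in U$ having a flight with $t\in[n,n+1)$ and $\rho e^{c_1\sqrt t}<s\delta$ has measure at most $Cs\delta(1+n)^{K_0}e^{-c_1\sqrt n}$. This is summable in $n$.

Fix $F$ and a compact subset of $U\setminus S^\pm$. By Lemma \ref{finite}, on a neighborhood of this set the flights with $t<F$ have clearance bounded below. For small $\delta$ only the terms $n\ge F$ contribute there. Let $\delta\to0$, then $F\to\infty$.
\end{proof}

\begin{Claim}\label{secant}
For $x_0\in U\setminus S^-$ there is a subspace $E(x_0)$ of dimension $d-1$ on which $Q(\xi)\ge c|\xi|^2$, with the following property. If $x_i\ne z_i$ tend to $x_0$ and have regular backward orbits with the same past, then every limit of $(z_i-x_i)/|z_i-x_i|$ lies in $E(x_0)$.
\end{Claim}
\begin{proof}
Let $E(x_0)$ be the set of tangent vectors $\xi$ with $Q(\xi)\ge0$ along the whole backward orbit. The limits above belong to it by Corollary \ref{decay}(a), since each iterate is $C^1$ near $x_0$.

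For $\xi\in E(x_0)$ the increments of $Q(\xi)$ have a finite sum. Conversely, if this sum is finite, then $Q(\xi)\to0$ in the past by Remark \ref{linear}, so $\xi\in E(x_0)$. The increments are nonnegative quadratic forms, hence $E(x_0)$ is a linear space. The last window gives $Q(\xi)\ge c|\xi|^2$ on it, so its dimension is at most $d-1$. It contains any limit, as $k\to-\infty$, of the $(d-1)$-dimensional spaces $\{\delta z_k=0\}$.
\end{proof}

\begin{Claim}\label{sheets}
Up to a set of zero $(2d-3)$-dimensional Hausdorff measure, $S^-$ is covered by countably many $C^1$ hypersurfaces whose normal vectors $\nu$ satisfy $Q(\nu)<0$.
\end{Claim}
\begin{proof}
By Lemma \ref{finite}, the backward orbit of a point of $S^-$ reaches a first singular point $z$ after finitely many regular collisions. Its line there is tangent to a scatterer, or $z\in\partial O\cap\partial O'$. By $(T_3)$ the latter set is a sphere of dimension $d-2$ or a point. In both cases the pairs $(z,v)$ form a $C^1$ manifold of dimension at most $2d-3$. Each sequence of subsequent reflections maps an open part of it to $U$ in a $C^1$ way. The points where the rank is less than $2d-3$ have a negligible image.

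At the other points, the tangent hyperplane of the image contains all the variations of the line which fix $z$. This is clear for $z\in\partial O\cap\partial O'$. For tangent lines, the hyperplane is given by the vanishing of the displacement at $z$ along $n(z)$. These variations form a space of dimension $d-1$. On it $Q$ vanishes at $z$, so it is positive definite at $\Sigma$. Thus this space is a graph $\delta p=P\delta q$ with $\langle Pb,b\rangle>0$ for $b\ne0$. A normal vector has the form $\nu=(-P^{\mathsf T}b,b)$, and $Q(\nu)<0$.
\end{proof}

\subsection{Proof of Proposition \ref{connected}}
Let $e$ be a unit vector and $y=x+\delta e$. By Claim \ref{bracket}, \eqref{same} holds for almost every $x$ such that $r^\pm(x),r^\pm(y)\ge C\delta$. By Claim \ref{sigma}, the other $x$ have measure $O(\delta)$. Hence $1_X$ has bounded variation in $U$. Write $D1_X=\nu\,|D1_X|$ with $|\nu|=1$. We show that
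\begin{equation}\label{sign}
Q(\nu)<0\qquad|D1_X|\text{-almost everywhere.}
\end{equation}

By De Giorgi's theorem, $|D1_X|$ is the $(2d-3)$-dimensional Hausdorff measure on a rectifiable set with normal $\nu$. Two rectifiable sets have the same tangent plane at almost every common point (see \cite{AFP} for both facts). So \eqref{sign} holds on $S^-$ by Claim \ref{sheets}.

Now fix $\epsilon>0$, a point $x_0\in U\setminus S^-$ and a unit vector $e\in E(x_0)$. Let $x$ belong to a small neighborhood $V$ of $x_0$, let $y=x+\delta e$, and suppose $r^-(x),r^-(y)\ge C\delta$. The line $z$ of Claim \ref{bracket} has a regular backward orbit. By Claim \ref{secant}, $z-x$ is within $\epsilon\delta$ of $E(x_0)$ if $V$ and $\delta$ are small. Then so is $z-y=z-x-\delta e$. But $Q\ge0$ on $E(x_0)$, while $Q(z-y)\le-c|z-y|^2$. Hence
\[|z-y|\le C\epsilon\delta.\]
The same holds with $x$ and $y$ exchanged. Thus the further condition $r^+(x),r^+(y)\ge C\epsilon\delta$ is enough for \eqref{same}.

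Let $\sigma^-$ and $\sigma^+_\epsilon$ be weak limits of $\delta^{-1}\mu|_{\{r^-<C\delta\}}$ and $\delta^{-1}\mu|_{\{r^+<C\epsilon\delta\}}$ along a common sequence $\delta\to0$. They do not depend on $x_0$ or $e$. Passing to the limit in the difference quotients gives
\[|\langle\nu,e\rangle|\,|D1_X|\le2\sigma^-+2\sigma^+_\epsilon\quad\text{on }V.\]
As at the end of the last proof, a unit vector with $Q(\nu)\ge0$ is not orthogonal to $E(x_0)$. By compactness, its projection to $E(x_0)$ has norm bounded below independently of $x_0$. Let $e$ run through an orthonormal basis of $E(x_0)$, and cover $U\setminus S^-$ by countably many sets $V$. Since $\sigma^-$ is carried by $S^-$, we get
\[|D1_X|\big(\{Q(\nu)\ge0\}\setminus S^-\big)\le C\sigma_\epsilon^+(U)\le C\epsilon.\]
As $\epsilon$ is arbitrary, \eqref{sign} follows. Exchanging past and future, the same argument gives $Q(\nu)>0$ almost everywhere. Therefore $D1_X=0$, and $1_X$ is almost everywhere constant on $U$.\qed

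\begin{coro}\label{dichotomy}
In each component of $\cD$, either almost every trajectory tends to infinity, or $T$ is conservative.
\end{coro}
\begin{proof}
Let $h^+$ (resp.\ $h^-$) be the indicator that some symbol occurs infinitely often in the future (resp.\ past). The sets $\{a_0=a\}$ have finite measure. By the Hopf decomposition, $h^+$ and $h^-$ are both equal almost everywhere to the indicator of the conservative part. By Proposition \ref{product}, almost every pair of points of a rectangle satisfies
\[h^-(x)=h^-([x,y])=h^+([x,y])=h^+(y).\]
So $h^+$ is almost everywhere constant on each rectangle, hence on $M_W$. If $h^+=0$, the collision points tend to infinity, and so does the trajectory by \eqref{horizon}.
\end{proof}

\subsection{Uniform connections}\label{uniformsec}
Rectangles \emph{based at} $o$ are defined as above with $o$ as the origin. If $\dist(q,\R^d\setminus\cD)\ge r$, let $M(q)$ be the set of flights meeting $B(q,r/2)$. Its measure depends only on $d$ and $r$.

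\begin{prop}\label{uniform}
For all $L,R_1,r$ there is $C_*$ with the following property. Let $\omega$ be $L$-tame at $o$, and let $G\subset B(o,R_1)$ be a compact connected set at distance at least $r$ from the scatterers. Then there is a family of at most $C_*$ rectangles based at $o$, of size at most $C_*$ and measure at least $1/C_*$, such that:
\begin{itemize}
\item[\textup{(a)}] the graph joining $\Lambda$ to $\Lambda'$ when $\mu(\Lambda\cap\Lambda')\ge1/C_*$ is connected;
\item[\textup{(b)}] for every $q\in G$, the family covers at least two thirds of the measure of $M(q)$.
\end{itemize}
\end{prop}
\begin{proof}
Otherwise take counterexamples $(\omega_i,G_i)$ with $o=0$ and $C_*=i$. After extraction, $G_i\to G$ in the Hausdorff metric, and the scatterers can be labelled so that they converge in $C^2$, locally in space. The limit $\omega$ is $L$-tame; note that distinct scatterers remain distinct by $(T_3)$. The set $G$ lies in one component of the limit free region. By Proposition \ref{connected}, there is a finite connected family of rectangles of $\omega$ which covers the flights meeting the $3r/4$-neighborhood of $G$, up to measure $\mu(M(q))/10$.

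A flight is determined by its line and the labels of its two scatterers. This identifies flights of $\omega$ with flights of $\omega_i$ and preserves $\mu$. Regular pieces persist under perturbation, and their clearances vary continuously. The indices $k^\pm(2^jN)$ of a given word also persist, by the choice of the parameters $N$.

Hence the data $(N,\sW^\pm)$ of a rectangle $\Lambda$ of $\omega$ define a rectangle $\Lambda_i$ of $\omega_i$ for large $i$. Moreover, for fixed $x\in\Lambda$ and $n$, the $\omega_i$-orbit of $x$ lies in $\hat\Lambda_i$ and satisfies all $(Y_m^\pm)$ with $m<n$, once $i$ is large. The constant in \eqref{tail} is uniform in $i$, so $\mu(\Lambda\setminus\Lambda_i)\to0$. Thus the $\Lambda_i$ satisfy the conclusion with a constant independent of $i$, a contradiction.
\end{proof}

\section{Dirichlet energy and escaping flux}\label{s4}
\subsection{The hitting martingale}
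Let $A\subset A'$ be finite sets of scatterers. For $x\in M$, put $u(x)=1$ if the sequence $a_1,a_2,\dots$ enters $A$ before it leaves $A'$, and $u(x)=0$ otherwise. This function depends only on the future, and its support has finite measure. Put
\[\capa(A,A')=\mu\{a_0\in A,\ u=0\}.\]
This number decreases to $\capa(A)$ as $A'$ increases to the whole configuration.

Let $\cF_k=\sigma(a_j:j\le k)$. Put $g_k=\E_\mu(u\,|\,\cF_k)$ and $\zeta=g_1-g_0$. The conditional expectations are well defined because $\mu$ is $\sigma$-finite on $\cF_k$.

\begin{lemm}\label{mart}
We have $\|\zeta\|_2^2\le2\capa(A,A')$, and $|g_{k+1}-g_k|\le|\zeta|\circ T^k$ for $k\ge0$.
\end{lemm}
\begin{proof}
We have $g_0\circ T=\E_\mu(u\circ T\,|\,\cF_1)$, and $s^2-t^2\le2(s-t)_+$ for $s,t\in[0,1]$. Hence
\[\|\zeta\|_2^2=\|g_1\|_2^2-\|g_0\circ T\|_2^2\le2\int(u-u\circ T)_+\,d\mu.\]
The integrand is the indicator of $\{a_1\in A,\ u\circ T=0\}$, which has measure $\capa(A,A')$.

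Consider the $\cF_k$-measurable event that one of $a_1,\dots,a_k$ lies in $A$ or outside $A'$. On it $u$ is already determined, so $g_{k+1}=g_k$. Off it $u=u\circ T^k$, so $g_{k+1}-g_k=\zeta\circ T^k$.
\end{proof}

Let $t_k=\tau_0+\dots+\tau_{k-1}$. We write $u_Y$ for the mean of $u$ over a set $Y$. For a rectangle $\Lambda$ put
\[\cE(\Lambda)=\int_{\hat\Lambda}\ \sum_{k\ge0}\frac{\zeta^2\circ T^k}{(1+t_k)^2}\,d\mu.\]

\begin{lemm}\label{poincare}
Let $\Lambda,\Lambda'$ be rectangles of size at most $s$, based at points where $\omega$ is $L$-tame. If $\mu(\Lambda\cap\Lambda')\ge1/s$, then
\[|u_\Lambda-u_{\Lambda'}|^2\le C_s\big(\cE(\Lambda)+\cE(\Lambda')\big).\]
\end{lemm}
\begin{proof}
By symmetry it suffices to bound $|u_\Lambda-u_{\Lambda\cap\Lambda'}|^2$ by $C_s\cE(\Lambda)$. Put
\[\phi=\frac{1_{\Lambda\cap\Lambda'}}{\mu(\Lambda\cap\Lambda')},\qquad\phi^*(x)=\frac{1_\Lambda(x)}{\mu(\Lambda)}\int_\Lambda\phi([x,y])\,\Theta(x,y)\,d\mu(y),\qquad\psi=\phi^*-\phi.\]
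For bounded $h$, the change of variables $\Phi$ gives
\[\int h\phi^*\,d\mu=\frac1{\mu(\Lambda)}\iint_{\Lambda\times\Lambda}h([x,y])\,\phi(x)\,d\mu(x)\,d\mu(y).\]
If $h$ depends only on the past, the right side is $\int h\phi\,d\mu$. If $h=u$, it is $u_\Lambda$. Hence
\[\E_\mu(\psi\,|\,\cF_0)=0,\qquad\int u\psi\,d\mu=u_\Lambda-u_{\Lambda\cap\Lambda'}.\]

The index $k^+(n)$ is a stopping time. Let $\cG_n$ be its $\sigma$-algebra. By \eqref{tail}, $\Lambda$ and $\Lambda'$ differ from $\cG_n$-measurable sets by measure at most $C_sn^{-10}$. Since $[x,y]$ depends only on the past of $x$, Proposition \ref{product} shows that $\phi^*$ oscillates by at most $C_se^{-c\sqrt n}$ on the trace on $\Lambda$ of each atom of $\cG_n$. As $\psi$ is bounded by $C_s$, the function $\psi_n=\psi-\E_\mu(\psi\,|\,\cG_n)$ satisfies $\|\psi_n\|_2\le C_sn^{-2}$. For $n\ge2N$ it vanishes outside $\hat\Lambda$, which is $\cG_n$-measurable.

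By martingale convergence, with $n$ running over $2N,4N,\dots$,
\[\int u\psi\,d\mu=\int(g_{k^+(2N)}-g_0)\,\psi\,d\mu+\sum_n\int(g_{k^+(2n)}-g_{k^+(n)})\,\psi_n\,d\mu.\]
The first term involves at most $s$ increments, so its square is at most $C_s\cE(\Lambda)$. Orthogonality of martingale increments and Lemma \ref{mart} give
\[\int_{\hat\Lambda}(g_{k^+(2n)}-g_{k^+(n)})^2\,d\mu\le I_n:=\int_{\hat\Lambda}\ \sum_{0\le k<k^+(2n)}\zeta^2\circ T^k\,d\mu.\]
By the Cauchy--Schwarz inequality, the square of the series is at most $C_s\sum_nn^{-2}I_n$. Finally $k<k^+(2n)$ implies $t_k\le2n+C_s$ on $\hat\Lambda$, so this sum is at most $C_s\cE(\Lambda)$.
\end{proof}

\subsection{Comparison with a graph}
\begin{defi}
A \emph{network} with constants $(L,R_1,r)$ is a set of points $o\in\R^d$, at mutual distances at least $1$, at each of which $\omega$ is $L$-tame. Each point is equipped with a nonempty set $G_o$ as in Proposition \ref{uniform}. We write $o\sim o'$ if $G_o\cap G_{o'}\ne\varnothing$.
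\end{defi}

\begin{prop}\label{energy}
There are $R_*$ and $C$, depending only on $d,\kappa,\eta$ and the constants of the network, with the following property. For all finite $A\subset A'$ there is a finitely supported function $p$ on the network such that
\[\sum_{o\sim o'}\big(p(o)-p(o')\big)^2\le C\capa(A,A'),\]
and $p(o)=1$ whenever all the scatterers meeting $B(o,R_*)$ belong to $A$.
\end{prop}
\begin{proof}
Let $\mathcal R_o$ be the family given by Proposition \ref{uniform}, and put $p(o)=u_\Lambda$ for one chosen $\Lambda\in\mathcal R_o$. For $\Lambda\in\mathcal R_o$, the flights of $\hat\Lambda$ lie in a ball $B(o,R_*)$ of uniform radius. So $p$ has finite support and takes the value $1$ where required.

If $q\in G_o\cap G_{o'}$, both families cover two thirds of $M(q)$. Hence some member of $\mathcal R_o$ meets some member of $\mathcal R_{o'}$ in measure at least $\mu(M(q))/(3C_*^2)$. Lemma \ref{poincare}, applied along a chain of bounded length, gives
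\[\big(p(o)-p(o')\big)^2\le C\sum_{\Lambda\in\mathcal R_o\cup\mathcal R_{o'}}\cE(\Lambda).\]
The graph has bounded degree. Each flight belongs to a bounded number of the sets $\hat\Lambda$, and then has length at least some $c_*>0$ by \eqref{long}. Therefore
\[\sum_{o\sim o'}\big(p(o)-p(o')\big)^2\le C\int\zeta^2\ \sum_{k\ge0}\Big(\frac{1_{\{\tau_0\ge c_*\}}}{(1+t_k)^2}\Big)\circ T^{-k}\,d\mu.\]
Along an orbit, the starting times of the flights of length at least $c_*$ are $c_*$-separated. So the inner sum is bounded, and Lemma \ref{mart} concludes.
\end{proof}

\section{Transience}\label{s5}
\subsection{Proof of Theorem \ref{A}}
We may assume $\eta\le1/2$. The scatterers are disjoint and contain balls of radius $1/\kappa$. So, after increasing $L$, the configuration is $L$-tame at every point.

The open $\eta/3$-neighborhoods of the scatterers are convex and have disjoint closures. For each $s\in\Z^d$ choose a point $q_s$ outside them, at bounded distance from $s$. Join $q_s$ to $q_{s'}$, for each lattice neighbor $s'$, by following the segment and going around each neighborhood along its boundary. Let $G_s$ be the union of these paths. This defines a network containing all the edges of $\Z^d$. The same construction shows that $\cD$ is connected.

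A finitely supported function on $\Z^d$ which equals $1$ on a ball of large radius $R/2$ has Dirichlet energy at least $cR^{d-2}$. By Proposition \ref{energy}, $\capa(A,A')\ge cR^{d-2}$ for all $A'$, and so $\capa(A)\ge cR^{d-2}$. In particular $T$ is not conservative. By Corollary \ref{dichotomy}, almost every trajectory tends to infinity.\qed

\subsection{A criterion for the Poisson gas}
Let $\omega$ be the Poisson configuration, of any intensity $\lambda>0$, and take $\eta=1/2$. Almost surely $\cD$ has at most one unbounded component \cite{MR}. For $\ell\ge1$, let $\cD_\ell$ be the open set of points which are joined in $\cD$ to some point at distance greater than $\ell$. Let $\mathcal U_\ell$ be the event that:
\begin{itemize}
\item $\cD_\ell$ meets $B(\ell s,\ell)$ for every $s\in\{-1,0,1\}^d$;
\item $\cD_\ell\cap B(0,2d\ell)$ lies in a single component of $\cD\cap B(0,4d\ell)$.
\end{itemize}

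\begin{prop}\label{criterion}
There is $\epsilon_0=\epsilon_0(d)>0$ such that the following holds. If $\P(\mathcal U_\ell)>1-\epsilon_0$ for some $\ell\ge1$, then almost surely $\cD$ has an unbounded component, in which almost every trajectory tends to infinity.
\end{prop}

For $s\in\Z^d$, let $q_s$ be the first point of $\cD_\ell\cap B(\ell s,\ell)$ in $\ell s+\mathbb Q^d$, for a fixed enumeration of $\mathbb Q^d$. Two sites are \emph{$*$-neighbors} if $|s-s'|_\infty=1$. We define the following defects.
\begin{itemize}
\item $\mathcal B_0(s)$: there is no compact connected set $G_s\subset B(\ell s,4d\ell)$, at distance greater than $r$ from the balls, which contains $q_s$ and the points $q_{s'}$ of all the $*$-neighbors. This includes the case where one of these points does not exist.
\item $\mathcal B_j(s)$, for $j\ge1$: one of $(T_1)$--$(T_3)$ fails at $o=\ell s$ for some $R\in[2^{j-1},2^j]$.
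\end{itemize}
The event $\mathcal B_j(s)$ depends on the process in $B(\ell s,C(d)2^j\ell)$. For $r$ small and $L$ large,
\begin{equation}\label{defects}
\P(\mathcal B_j(s))\le\epsilon_02^{-7dj}\qquad(j\ge0).
\end{equation}
For $j=0$ this follows from the hypothesis, because paths in the open set $\cD$ stay at positive distance from the balls. For $(T_1)$ it is a Poisson tail bound. For $(T_3)$, the expected number of pairs which are too close is at most $C\lambda^2L^{-d}2^{dj-8dj}$. For $(T_2)$, approximate the segments of length $L2^{(j-1)/2}$ by a net of at most $C2^{2dj}$ segments. The tube of radius $1/4$ around one of these contains no Poisson point with probability at most $\exp(-c\lambda L2^{j/2})$.

A site is \emph{bad} if it has a defect, and \emph{good} otherwise. The good sites form a network, in which $*$-neighbors are joined. \emph{Clusters} are the nearest-neighbor components of the set of bad sites. In the next claim, constants depend only on $d$.

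\begin{Claim}\label{clusters}
If $\epsilon_0$ is small, the probability that $0$ lies in a cluster of diameter at least $n$ is at most $C\epsilon_0(1+n)^{-6d}$, for every $n\ge0$.
\end{Claim}
\begin{proof}
We follow \cite{Go}. Let $\pi(n)$ be the probability that $[-n,n]^d$ is joined to the complement of $[-2n,2n]^d$ by sites having a defect with $2^j\le n$. This event depends only on the process within distance $Cn\ell$ of the origin.

Fix a large integer $b=b(d)$ and consider such a crossing at scale $bn$. Either a site of $[-3bn,3bn]^d$ has a defect with $2^j>n$, or there are crossings at scale $n$ around two points of $n\Z^d\cap[-3bn,3bn]^d$ at distance at least $bn/2$. Two such crossings are independent. By \eqref{defects},
\[\pi(bn)\le C\pi(n)^2+C\epsilon_0n^{-6d},\qquad\pi(1)\le C\epsilon_0.\]
For small $\epsilon_0$, induction gives $\pi(n)\le C'\epsilon_0n^{-6d}$ when $n$ is a power of $b$. Adding the probability of a defect with $2^j>n$ in $[-3n,3n]^d$ proves the claim.
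\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Call a site \emph{exterior} if it is good and no cluster separates it from infinity. A cluster which contains $0$ or separates it from infinity contains a site $ne_1$, $n\ge0$, and has diameter at least $n$. By Claim \ref{clusters}, $0$ is exterior with positive probability if $\epsilon_0$ is small. By ergodicity, almost surely there is an exterior site $s_0$.

For a cluster $F$, let $\partial F$ be the set of sites adjacent to $F$ and joined to infinity outside $F$. These sites are good, and $\partial F$ is $*$-connected because $F$ is finite and connected \cite{Ti}.

Follow an infinite self-avoiding lattice path from $s_0$. When it steps from an exterior site into a cluster $F$, jump to the site following its last visit to $F$. Both ends of the jump lie in $\partial F$. The second is again exterior, since the two are joined through $F$ without meeting any other cluster. Replace the jump by a simple $*$-path in $\partial F$. We obtain a path of good sites going to infinity, in which each cluster is bypassed at most once.

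Now choose the initial path at random, staying at bounded distance from a ray of uniformly distributed direction. It visits a site $s$ with probability at most $C(1+|s-s_0|)^{1-d}$. For a $*$-edge $e$, let $Z_e$ be the largest diameter of a cluster adjacent to an end of $e$. The modified path uses $e$ an expected number of times at most
\[\vartheta(e)=C(1+Z_e)^{2d}\,(1+\dist(e,s_0))^{1-d}.\]
By Claim \ref{clusters}, $\E(1+Z_e)^{4d}$ is bounded. Since $d\ge3$, almost surely $\sum_e\vartheta(e)^2<\infty$, for all choices of $s_0$.

Let $A$ be the set of balls meeting $B(\ell s_0,R_*)$, and let $p$ be given by Proposition \ref{energy}. Along the modified path, $p$ goes from $1$ to $0$. Averaging over the path gives
\[1\le\sum_{e=\{s,s'\}\text{ good}}\vartheta(e)\,|p(\ell s)-p(\ell s')|\le\Big(C\capa(A,A')\sum_e\vartheta(e)^2\Big)^{1/2}.\]
This holds for all $A'$, so $\capa(A)>0$. By Poincar\'e recurrence, $T$ is conservative on the bounded components of $\cD$. Hence there is an unbounded component, on which $T$ is not conservative. It is unique, and Corollary \ref{dichotomy} applies to it.
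\end{proof}

\subsection{Proof of Theorem \ref{B}}
For $\lambda<\lambda_c$, the diameter of a component of the union of the balls has an exponential tail \cite{MR}. So, with probability tending to $1$ as $\ell\to\infty$, all the components meeting $B=B(0,2d\ell)$ have diameter less than $\ell/10$. By Proposition \ref{criterion}, it suffices to show that $\mathcal U_\ell$ then holds. We use that two connected open sets covering $\R^d$ have a connected intersection, by the Mayer--Vietoris sequence.

Fill in the bounded holes of each of these components, and keep the maximal filled sets. They are finitely many disjoint compact connected sets, with connected complements. So the complement $W$ of their union is connected and unbounded, and $W\cap B\subset\cD$. Clearly $\cD_\ell\subset W$. For $s\in\{-1,0,1\}^d$, the connected ball $B(\ell s,\ell)$ is not covered by the filled sets, so it contains a point of $W$. Following a path in $W$ from this point shows that it lies in $\cD_\ell$.

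Let $V$ be the union of $B$ and of thin open neighborhoods of the filled sets. Then $V$ is connected, $V\cup W=\R^d$, and $V\cap W\subset\cD\cap B(0,4d\ell)$. So $V\cap W$ is connected, and it contains $\cD_\ell\cap B$. Thus $\mathcal U_\ell$ holds.\qed

\appendix
\section{Proofs of the estimates on weak orbits}\label{aA}
\begin{proof}[Proof of Lemma \ref{window}]
We have $\sum\theta_k\ge\eta/H$, the sum being over the interior collisions of the window. Otherwise the orbit would stay at distance less than $\eta$ from a straight segment of length $H$, and would enter a scatterer by \eqref{horizon}. By \eqref{mono}, some interior collision satisfies $|\Delta_k|^2\le CHE$.

Let $P$ denote the successive distances from $z'_k$ and $z'_{k+1}$ to the line of the flight $k$. We have just seen that $\min P^2\le CHE$. At the collision $k$, $P^2$ changes by
\[\big|\langle\Delta_k,v_k\rangle^2-\langle\Delta_k,v_{k-1}\rangle^2\big|\le2|\Delta_k|\,e_k.\]
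These changes add up to at most $CE$. Along the flight $k$, $P$ changes by at most $\tau'_k|w_k|$. The weak orbit minimizes length between its endpoints, so $\sum\tau'_k\le3H+4\kappa$. Since $\sum\tau'_k|w_k|^2\le2E$, we get $\sum\tau'_k|w_k|\le C\sqrt{HE}$. Hence
\[\max P^2\le CHE+C\sqrt{HE}\,\max P,\]
which is the second assertion.

As $\sum\tau_k\ge H$, some flight has $f_k\le E/H$. Split $\Delta_k$ into its parts orthogonal and parallel to $v_k$. This gives
\[|Q_k^+|\le|w_k|\max P+2\kappa f_k\le CE.\]
Since $Q$ varies by $E$ over the window, the first assertion follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stable}]
Let $j\in\{k,k+1\}$ and write $\Delta_j=\Delta^\perp+sv_k$, with $|\Delta^\perp|\le\epsilon$. We have $0\le\langle\Delta_j,n(z_j)\rangle\le\epsilon^2/\theta_j\le\epsilon$ and $|\langle v_k,n(z_j)\rangle|=\theta_j/2$. Hence $|s|\le4\epsilon/\theta_j$ and $|\Delta_j|\le6\epsilon/\theta_j$.

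Since $\tau_k\ge100\epsilon/\theta_j$, the vector $z'_{k+1}-z'_k$ has component at least $0.9\tau_k$ along $v_k$, and at most $2\epsilon$ across it. So $|v'_k|=1$ and $|w_k|\le3\epsilon/\tau_k\le\theta_j/10$.

If this holds for the neighboring flights too, then $\theta'_j:=|v'_j-v'_{j-1}|\ge0.8\theta_j>0$. So the normal cone at $z'_j$ is nontrivial. Thus $z'_j\in\partial O_{a_j}$, and the reflection there is specular and transversal. For $a\ne a_j$,
\[(\theta'_j)^2\ge0.64\rho_k,\qquad\theta'_j\dist(z'_j,O_a)\ge0.8(\rho_k-6\epsilon).\]
Each point of $[z'_k,z'_{k+1}]$ is within $\epsilon$ of $[z_k,z_{k+1}]$, or within $6\epsilon/\theta_j$ of an endpoint $z_j$. So it is at distance at least $(\rho_k-6\epsilon)/2$ from every third scatterer. All these bounds exceed $\rho_k/4$.
\end{proof}

\section{Proof of Proposition \ref{product}}\label{aB}
Here constants may depend on $N$. Along the orbits of $Y_N$, the quantities $1/\theta_k$ and $1/\tau_k$ at time $t$, and the number of collisions up to time $t$, are bounded by a fixed polynomial in $|t|$. Such factors are absorbed by $e^{-c\sqrt{|t|}}$.

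\paragraph{The measure in endpoint coordinates}
Consider a regular piece from $z_i$ to $z_j$. Let $\cH$ be the Hessian of its length with respect to the interior collision points, in orthonormal frames. With $\xi_i=\xi_j=0$, it is given by
\[\cH(\xi)=\sum_k\frac{|\pi_k(\xi_{k+1}-\xi_k)|^2}{\tau_k}+\sum_k\theta_k\,\mathrm{II}_{z_k}(\xi_k),\]
where $\pi_k$ is the projection to $v_k^\perp$ and $\mathrm{II}$ is the second fundamental form. It is block tridiagonal, and
\begin{equation}\label{positive}
\cH\ge\operatorname{diag}(\theta_k/\kappa).
\end{equation}
So $(z_i,z_j)$ are local coordinates on $M$. By \eqref{mono} they determine the piece, given its itinerary.

The mixed Hessian of $|z_{k+1}-z_k|$ has determinant of modulus $\beta_k=\theta_k\theta_{k+1}/(4\tau_k^{d-1})$, and $\mu=\beta_i\,dz_i\,dz_{i+1}$. The reflection equations at the interior points have Jacobian $\prod_{i<k<j}\beta_k$ in the variables $z_{i+2},\dots,z_j$. They have Jacobian $\det\cH$ in the variables $z_{i+1},\dots,z_{j-1}$. Hence
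\[\mu=J\,dz_i\,dz_j,\qquad J=\frac{\prod_{i\le k<j}\beta_k}{\det\cH}.\]
For $x\in\Lambda$ let $J_n(x)$ be this density for $i=k^-(n)$ and $j=k^+(n)$. Put
\[\Theta_n(x,y)=\frac{J_n([x,y])\,J_n([y,x])}{J_n(x)\,J_n(y)}.\]

A lower bound of the form \eqref{positive} passes to principal submatrices, to block diagonal truncations and to convex combinations. It bounds the blocks of the inverse matrix polynomially. Integrating the derivative of $\log\det$ along a segment gives:
\begin{itemize}
\item[$(*)$] For two such matrices with the same index set, the difference of the values of $\log\det$ is at most the sum over $k$ of the norm of the difference of their $k$-th block rows, weighted by a polynomial in the time of the collision $k$.
\end{itemize}
If corresponding collision points are close, then so are the rows, in suitably chosen frames and up to a polynomial factor. This is where the Lipschitz bound on the shape operator is used.

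\paragraph{Boundedness}
Delete from each of the four Hessians the off-diagonal blocks of the flight $0$. By $(*)$ this changes $\log\det$ by $O(1)$. By $(*)$ and Corollary \ref{close}, the past blocks of $x$ and $[x,y]$ have comparable determinants, and so do the future blocks of $y$ and $[x,y]$. The same holds for $[y,x]$, and for the products of the $\beta_k$. Thus $|\log\Theta_n|\le C$.

\paragraph{Dependence on the remote future}
Let $x,x'$ agree up to $k^+(m)$, with $m$ large and $n\ge m$. Then $[x,y]=[x',y]$, so
\begin{equation}\label{cross}
\log\frac{\Theta_n(x,y)}{\Theta_n(x',y)}=\log J_n([y,x])-\log J_n(x)-\log J_n([y,x'])+\log J_n(x').
\end{equation}
Put $k_1=k^+(m/4)$ and $k_2=k^+(m/2)$. We claim that each of these four orbits satisfies
\begin{equation}\label{split}
\log\det\cH=\log\det\cH_{\le k_2}+\log\det\cH_{>k_1}-\log\det\cH_{(k_1,k_2]}+O(e^{-c\sqrt m}),
\end{equation}
where the subscripts denote principal submatrices.

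Multiply the off-diagonal blocks of the flights $k_1$ and $k_2$ by $s_1,s_2\in[0,1]$, and call the result $\cH(s_1,s_2)$. The error in \eqref{split} is the integral of $\partial_{s_1}\partial_{s_2}\log\det\cH(s_1,s_2)$ over the unit square. So it suffices to show that the blocks of $\cH(s_1,s_2)^{-1}$ between $\{k_1,k_1+1\}$ and $\{k_2,k_2+1\}$ are $O(e^{-c\sqrt m})$.

Let $\xi$ be a column of this inverse with index $k_2$ or $k_2+1$. It is polynomially bounded in $m$ on $[k_1+1,k_2]$, and solves the linearized reflection equations inside this interval. So it is the derivative of a family of regular pieces there. By Remark \ref{linear} and the argument of Corollary \ref{decay}, $Q(\xi)=O(e^{-c\sqrt m})$ near $k_*=k^+(3m/8)$. Hence $\xi_{k_*}=O(e^{-c\sqrt m})$ by \eqref{mono}. The part of $\xi$ with indices less than $k_*$ is the image under $(\cH(s_1,s_2)_{<k_*})^{-1}$ of a vector supported at $k_*-1$, of norm at most $|\xi_{k_*}|/\tau_{k_*-1}$. So $\xi_{k_1}$ and $\xi_{k_1+1}$ are $O(e^{-c\sqrt m})$. This proves \eqref{split}.

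Insert \eqref{split} in \eqref{cross}, and split the products of the $\beta_k$ at $k_1$. The terms with indices at most $k_2$ cancel between $x$ and $x'$, and between $[y,x]$ and $[y,x']$. The remaining terms, with indices greater than $k_1$, cancel between $x$ and $[y,x]$, and between $x'$ and $[y,x']$. By $(*)$ and Corollary \ref{close}, each cancellation has an error $O(e^{-c\sqrt m})$. Hence \eqref{cross} is $O(e^{-c\sqrt m})$.

The same estimate holds for the remote past, and for the variable $y$. So a subsequence of $\Theta_n$ converges uniformly on $\Lambda\times\Lambda$ to a continuous function $\Theta$. It satisfies the bounds of the proposition, and $\Theta\cdot\Theta\circ\Phi=1$.

\paragraph{Identification of the Jacobian}
Take the weak orbit with the itinerary of $[x,y]$ from $k^-(n)$ to $k^+(n)$, which starts at the corresponding collision point of $x$ and ends at that of $y$. By Corollary \ref{close}, its endpoints are within $Ce^{-c\sqrt n}$ of those of $[x,y]$. So $|Q|\le Ce^{-c\sqrt n}$ along it. By Lemmas \ref{window} and \ref{stable}, for large $n$ it is regular and uniformly $O(e^{-c\sqrt n})$-close to $[x,y]$. (At its two extreme vertices, which lie on the boundaries, the bound on $\Delta$ is given.) Let $[x,y]_n\in M$ be its flight $0$.

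The map $\Phi_n(x,y)=([x,y]_n,[y,x]_n)$ is injective on $\Lambda\times\Lambda$, since its value determines the truncated itineraries and the four endpoints. It converges uniformly to $\Phi$. In endpoint coordinates it is a permutation, so its Jacobian is a ratio of four densities $J$. By $(*)$ this ratio is $\Theta_n(1+o(1))$.

For continuous $h\ge0$ on $M\times M$, the change of variables formula and the compactness of $\Lambda$ give
\[\iint_{\Lambda\times\Lambda}(h\circ\Phi)\,\Theta\,d\mu\,d\mu=\lim\iint_{\Phi_n(\Lambda\times\Lambda)}h\,d\mu\,d\mu\le\iint_{\Lambda\times\Lambda}h\,d\mu\,d\mu.\]
Applying this to a continuous extension of $(h\circ\Phi)\Theta$ gives the reverse inequality. So $\Theta$ is the Jacobian of $\Phi$.\qed

\end{document}
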